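\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}
\usepackage[T1]{fontenc}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
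\newcommand{\cG}{\mathcal{G}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\Tbar}{\overline{\Theta}}
\numberwithin{equation}{section}

\title[Primitive divisors on abelian varieties over function fields]{Primitive divisors of sequences attached to abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Zsigmondy theorem for abelian varieties of every dimension $g\geq 2$ over function fields of curves in characteristic zero.

Let $\Theta$ be an irreducible ample divisor on such a variety and let $P$ be a point with no constant quotient. Intersecting $P,2P,\ldots$ with $\Theta$ gives divisors $D_1,D_2,\ldots$ on the base curve. For an elliptic curve and its origin this construction gives the elliptic divisibility sequences. For $g\geq 2$ there is no divisibility property, and a term can share points with any of its predecessors.

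We show that all but finitely many terms contain a new point, and that the new points make up a proportion of $D_n$ that tends to $1$. On a simple abelian variety, one Zsigmondy bound serves the whole Mordell--Weil group. As an application, on any complex curve of genus at least two, almost all Weierstrass points of order $n$ have no smaller order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $P$ be a point of infinite order on an elliptic curve over $\QQ$. The square roots of the denominators of $x(P),x(2P),\ldots$ form an \emph{elliptic divisibility sequence}. Silverman \cite{Si88} proved that from some index on, every term has a prime factor that divides no earlier term. Cheon and Hahn \cite{CH} treated number fields. Over function fields of characteristic zero the theorem is due to Ingram, Mah\'e, Silverman, Stange and Streng \cite{IMSSS}. Naskr\k{e}cki \cite{Na} gave explicit bounds for the index, and Naskr\k{e}cki and Streng \cite{NS} found the optimal bound for constant $j$-invariant.

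These sequences can be defined in any dimension. Let $K$ be an algebraically closed field of characteristic zero, $C$ a smooth projective irreducible curve over $K$, and $F=K(C)$. Let $A$ be an abelian variety of dimension $g$ over $F$, with N\'eron model $\cA\to C$. Let $\Theta$ be an effective divisor on $A$, with closure $\Tbar$ in $\cA$. A point $Q\in A(F)$ gives a section $\sigma_Q:C\to\cA$, and if $Q\notin\Theta$ we put
\begin{equation}\label{eq:def}
D_Q=\sigma_Q^*(\Tbar).
\end{equation}
The \emph{sequence of $(A,\Theta,P)$} is $D_n=D_{nP}$ for $n\geq1$, where the indices with $nP\in\Theta$ are left out. We identify the points of $C$ with the valuations of $F/K$. A valuation is \emph{primitive} for $D_n$ if it occurs in $D_n$ and in no $D_m$ with $m<n$. We call $N$ a \emph{Zsigmondy bound} if, for all $n>N$, the term $D_n$ is defined and has a primitive valuation.

The results above concern $g=1$ and $\Theta=(O)$. They rely on the identity $\gcd(D_m,D_n)=D_{\gcd(m,n)}$, by which only the proper divisors of $n$ compete with $n$. This identity comes from the fact that $\{O\}$ is a subgroup, and it has no analogue for an irreducible ample divisor in higher dimension. There $D_n$ has degree about $n^2$, while the earlier terms together have degree about $n^3$. A bound $\deg\gcd(D_m,D_n)\leq\varepsilon n^2$, which is what inequalities of Vojta type provide, falls short by a factor $n$. In this paper we bound the overlap of $D_n$ with all earlier terms at once.

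\subsection{Our results}

A point is \emph{constant} if, up to torsion, it comes from a $K$-point of an abelian variety over $K$. A point is \emph{nowhere constant} if no non-zero endomorphism sends it to a constant point; see Definition~\ref{def:const}. If $A$ is geometrically simple and not isotrivial, then this just means that the point has infinite order.

In the following three theorems we assume that $g\geq2$ and that $\Theta$ is geometrically integral and ample. We write $D_n^{\mathrm{new}}$ for the part of $D_n$ supported on its primitive valuations.

\begin{thmA}
Let $P\in A(F)$ be nowhere constant. Then the sequence of $(A,\Theta,P)$ has a Zsigmondy bound. More precisely, there is a $c>0$ such that $D_n$ has at least $cn^2$ primitive valuations for all large $n$, and
\[
\lim_{n\to\infty}\frac{\deg D_n^{\mathrm{new}}}{\deg D_n}=1.
\]
\end{thmA}

Nothing is assumed about the endomorphisms, the monodromy or the reduction of $A$. Both $A$ and $\Theta$ may be defined over $K$. For simple abelian varieties the bound is independent of the point.

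\begin{thmB}
Suppose that $A$ is geometrically simple. Then there is an $N=N(A,\Theta)$ that is a Zsigmondy bound for every non-constant $P\in A(F)$. If $P$ lies outside finitely many cosets of the group of constant points, then every term $D_n$ with $n\geq1$ is defined and has a primitive valuation.
\end{thmB}

Behind both theorems is the following estimate.

\begin{thmC}
Suppose that $K=\CC$ and that $P\in A(F)$ is nowhere constant. Fix $\kappa\geq1$ and a compact set $\Omega\subset C(\CC)$ of points of good reduction. Let $e_n$ be the number of points of $\Omega$ that occur both in $D_n$ and in some $D_m$ with $1\leq m\leq n^\kappa$ and $m\neq n$.
\begin{enumerate}
\item There is an $\eta>0$ such that $e_n=O(n^{2-\eta})$.
\item If $A$ is geometrically simple, then $e_n=O_\varepsilon(n^\varepsilon)$ for every $\varepsilon>0$.
\end{enumerate}
\end{thmC}

Applied to a curve in its Jacobian, these results show that almost all Weierstrass points of order $n$ are new (Example~\ref{ex:weierstrass}).

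We do not compute the bounds, and the method is confined to characteristic zero. It does not settle the problem, recalled in \cite{NS}, of finding a uniform Zsigmondy bound for elliptic curves over $\QQ$.

\subsection{Known results about related sequences}

For $g=1$, Slob \cite{Sl} treats the case where $\Theta$ is a torsion point. In higher dimension, most work concerns the pull-back of the zero section rather than of a divisor. This keeps the divisibility property \cite{Si05}, but over a curve the intersections become unlikely; see \cite{GHT,BCT}. Over a base of larger dimension, Nguyen-Dang and Nguyen \cite{NN} show that a section takes all large orders if its Betti map is generically submersive. For orbits of endomorphisms of projective space, Silverman \cite{Si13} obtains primitive divisors from Vojta's conjecture. The heights of such orbits grow exponentially, so the difficulty described above does not arise.

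Multiplicities within a single term are studied by Buium \cite{Bu} for abelian varieties, and in \cite{CDMZ,UU,Ot} for elliptic and split families. Higher Weierstrass points are equidistributed by work of Mumford and Neeman \cite{Ne}. Silverman and Voloch \cite{SV} study the points that are Weierstrass points of infinitely many orders.

\subsection{Overview and main ideas of the proof}

We use the strategy of Pila and Zannier, which Masser and Zannier \cite{MZ} brought to families of abelian varieties. As in \cite{HP,BC,CDMZ}, the objects we count are integer coefficients of relations between logarithms and periods. Unlike the usual applications, ours needs no lower bound for Galois orbits, because we compare the count with the number of points of $D_n$.

Over a small disc, let $\beta(t)\in\RR^{2g}$ be the Betti coordinates of $P$. A common point $t$ of $D_n$ and $D_m$ gives the integer vector
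\[
(m,k,l)=\bigl(m,\lfloor n\beta(t)\rfloor,\lfloor m\beta(t)\rfloor\bigr)
\]
on a definable set. The index $m$ is one of the coordinates, so one application of the Pila--Wilkie theorem covers all earlier terms.

The main work is to understand the semialgebraic arcs on this set. Section~\ref{sec:betti} puts Gao's mixed Ax--Schanuel theorem in a suitable form. In Section~\ref{sec:arc} we show that on any such arc, either a projection of $k$ is constant, or the two multiples of $P$ are related by a birational symmetry of $\Theta$. The symmetries form a finite group because $\Theta$ is of general type, and Section~\ref{sec:sym} shows that they play no role for large $n$. The remaining arcs confine $t$ to sets of small area, which gives the count in Section~\ref{sec:count}.

In Section~\ref{sec:single} we show that $D_n$ has at least a constant times $n^2$ distinct points in the disc. Section~\ref{sec:examples} contains examples, and Section~\ref{sec:proof} completes the proofs.

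\section{Constant points and Betti coordinates}\label{sec:betti}

\begin{definition}\label{def:const}
A point $Q\in A(\Fbar)$ is \emph{constant} if there are an abelian variety $A_0/K$ and a homomorphism $(A_0)_{\Fbar}\to A_{\Fbar}$ such that a positive multiple of $Q$ lies in the image of $A_0(K)$. A point $P$ is \emph{nowhere constant} if $fP$ is non-constant for every non-zero $f\in\End(A_{\Fbar})$.
\end{definition}

The constant points form a group, and homomorphisms preserve them. By the Lang--N\'eron theorem \cite[Chapter~6]{La}, the group $A(F)$ is finitely generated modulo its constant points.

\begin{notation}\label{not:setup}
In Sections \ref{sec:betti}--\ref{sec:single} we take $K=\CC$ and $g\geq2$, with $\Theta$ geometrically integral and ample. We also assume the following, which Section~\ref{sec:proof} shows to be harmless.
\begin{enumerate}[(i)]
\item No non-zero translation of $A_{\Fbar}$ preserves $\Theta$.
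\item All endomorphisms of $A_{\Fbar}$ are defined over $F$, and $A$ is $F$-isogenous to a principally polarized abelian variety with full level $4$ structure.
\item The finitely many elements $R$ of Lemma~\ref{lem:sym} lie in $A(F)\otimes\QQ$.
\end{enumerate}
Let $S\subset C$ be the locus of good reduction. Fix an open coordinate disc $U^+\subset S(\CC)$ and closed discs $U\subset U'\subset U^+$ with $U$ in the interior of $U'$. Over $U^+$ we write
\[
\cA_t=\CC^g/\omega(t)\ZZ^{2g},\qquad \omega(t)=(1_g\ \ \tau(t))\,\gamma_0,
\]
where $\tau$ is a holomorphic map to the Siegel upper half space and $\gamma_0\in\GL_{2g}(\QQ)$ accounts for the isogeny in (ii). We regard $F$ and $\CC(\tau)$ as fields of meromorphic functions on $U^+$.

Put $\End^0(A)=\End(A)\otimes\QQ$. An element $f\in\End(A)\otimes\RR$ acts on $\RR^{2g}$ by a constant matrix, also denoted by $f$. It acts on $\CC^g$ by the matrix $f_a$ with $f_a\omega=\omega f$, whose entries lie in $\CC(\tau)$. An abelian subvariety $B\subset A^r$ gives a constant subspace $B_\RR\subset\RR^{2gr}$.
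\end{notation}

A point $Q\in A(F)$ has a holomorphic logarithm $z_Q:U^+\to\CC^g$. Its \emph{Betti coordinates} are the real analytic map $\beta_Q:U^+\to\RR^{2g}$ with $z_Q=\omega\beta_Q$. We choose the logarithm so that $\beta_Q$ lies in $[0,1)^{2g}$ at the centre of $U$. Constant points have constant Betti coordinates.

Let $\cB$ be the real vector space spanned by the maps $\beta_Q$ and the constant maps, and let $\cM$ be its quotient by the constant maps. Both are finite-dimensional modules over $\End(A)\otimes\RR$, and $\omega h$ is holomorphic for every $h\in\cB$. We write $[h]$ for the class of $h$ in $\cM$. Fix a norm on $\cM$, and put $\|h\|=\|[h]\|$. We call $\xi\in\cM$ \emph{generic} if $f\xi\neq0$ for all non-zero $f\in\End^0(A)$.

\subsection{Functional transcendence}

\begin{theorem}[{Gao \cite[Theorem~1.1]{Gao20}, \cite[Proposition~1.1]{Gao17}}]\label{thm:gao}
Let $\mathfrak A\to\mathbf A$ be the universal principally polarized abelian variety of some dimension with level $4$ structure, and let $\mathcal X\to\mathfrak A$ be its uniformization. Let $\mathcal Z$ be an irreducible analytic germ in the graph of this uniformization, and let $W\subset\mathfrak A$ be the smallest bi-algebraic subvariety containing the projection of $\mathcal Z$. Then
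\[
\dim\mathcal Z^{\mathrm{Zar}}\geq\dim W+\dim\mathcal Z.
\]
The image $M\subset\mathbf A$ of $W$ is bi-algebraic. Up to a finite cover of $M$, the variety $W$ is the translate of an abelian subscheme by a torsion section and a constant section of the isotrivial part.
\end{theorem}

\begin{proposition}\label{prop:AS}
Let $y$ be a holomorphic section of $\cA^r$ over a disc in $U^+$, with logarithm $u$. Suppose that the first component of $y$ is a non-constant point of $A(F)$. Then there are an abelian subvariety $B\subset A^r$ and a constant point $c\in A^r(\Fbar)$ such that $y$ lies in a branch of $B+c$ over a smaller disc, and
\[
\trdeg_{\CC(\tau)}F(\tau,u,y)\geq\dim B+1.
\]
\end{proposition}

\begin{proof}
The statement is invariant under isogeny, so we may assume that $\cA^r$ is a pull-back of $\mathfrak A$. The map $t\mapsto(\cA^r_t,y(t))\in\mathfrak A$ is non-constant, by the hypothesis on the first component. Apply Theorem~\ref{thm:gao} to its lift to the graph. Pulling back the description of $W$ gives $B$ and $c$ with $\dim W=\dim M+\dim B$, and
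\[
\trdeg_\CC F(\tau,u,y)\geq\dim M+\dim B+1.
\]
Since $M$ is bi-algebraic, we have $\trdeg_\CC\CC(\tau)\leq\dim M$. The result follows by subtraction.
\end{proof}

\begin{lemma}\label{lem:indep}
Let $P\in A(F)$ be nowhere constant.
\begin{enumerate}
\item We have $\trdeg_{\CC(\tau)}F(\tau,z_P)=g+1$. In particular, the $g$ coordinates of $z_P$ are algebraically independent over $\CC(\tau)$.
\item The map $f\beta_P$ is non-constant for every non-zero $f\in\End(A)\otimes\RR$. In particular, $[\beta_P]$ is generic.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:AS} to $y=P$. If $B\neq A$, then a non-zero endomorphism killing $B$ sends $P$ to a constant point. So $B=A$, which gives (1). If $f\beta_P$ equals a constant $c$, then $f_az_P=\omega c$. By (1) this forces $f_a=0$, hence $f=0$.
\end{proof}

\begin{lemma}\label{lem:lattice}
Suppose that $A$ is simple. Then every non-zero element of $\cM$ is generic, and $Q\mapsto[\beta_Q]$ identifies $A(F)$ modulo constant points with a lattice in $\cM$.
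\end{lemma}

\begin{proof}
The first assertion holds because $\End^0(A)$ is a division algebra. Let $\Gamma$ be the quotient of $A(F)$ by its constant points; it is finitely generated and torsion-free. Choose $P_1,\ldots,P_r\in A(F)$ that form a basis of $\Gamma\otimes\QQ$ over $\End^0(A)$. Then $(P_1,\ldots,P_r)$ is a nowhere constant point of $A^r$. The proof of Lemma~\ref{lem:indep}, applied to this point, shows that $\sum f_i[\beta_{P_i}]=0$ with $f_i\in\End(A)\otimes\RR$ only if all $f_i$ vanish. Hence $\Gamma\otimes\RR\to\cM$ is an isomorphism.
\end{proof}

\section{Symmetries of the divisor}\label{sec:sym}

Let $\cG$ be the set of pairs $(\chi,R)\in\End^0(A)^\times\times(A(\Fbar)\otimes\QQ)$ for which there is a birational automorphism $\gamma$ of $\Theta_{\Fbar}$ with
\[
\gamma(x)=\chi x+R.
\]
We mean that this is an identity of rational maps $\Theta\dashrightarrow A$ after multiplication by a positive integer. Composition makes $\cG$ a group. The next lemma does not use assumption (iii).

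\begin{lemma}\label{lem:sym}
The group $\cG$ is finite. For $(\chi,R)\in\cG$, the element $\chi$ has finite order, and $\chi=1$ implies $R=0$.
\end{lemma}

\begin{proof}
Since $g\geq2$ and $\Theta$ has trivial stabilizer, $\Theta$ is not contained in a translate of a proper abelian subvariety. So $\gamma$ determines $(\chi,R)$. A subvariety of an abelian variety with finite stabilizer is of general type, and a variety of general type has only finitely many birational automorphisms \cite[Theorem~10.9 and Corollary~14.3]{Ue}. Hence $\cG$ is finite. The last assertion holds because $A(\Fbar)\otimes\QQ$ is torsion-free.
\end{proof}

By (iii), each of these $R$ has a class $[\beta_R]\in\cM$.

\begin{lemma}\label{lem:nosym}
Let $\Xi\subset\cM$ be a compact set of generic elements of norm $1$. There is a $T_0\geq 1$ with the following property. Let $\xi\in\RR_{>0}\Xi$, and let $n\geq1$ and $m\geq0$ be distinct real numbers with $n\|\xi\|\geq T_0$. Then
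\[
(m-n\chi)\xi\neq[\beta_R]\qquad\text{for all }(\chi,R)\in\cG.
\]
\end{lemma}

\begin{proof}
If $\chi=1$, then the right side is zero and the left side is not. Suppose $\chi\neq1$. Then $\chi$ is diagonalizable on $\cM\otimes\CC$, and its eigenvalues are roots of unity. Each eigenvalue $\zeta\neq1$ satisfies $|m-n\zeta|\gg n$ for all $m\geq0$. Therefore
\[
\|(m-n\chi)\xi\|\gg n\|(\chi-1)\xi\|\gg n\|\xi\|,
\]
where the last step holds because $\chi-1$ has no zero on the compact set $\Xi$. For large $T_0$ this exceeds each of the finitely many numbers $\|\beta_R\|$.
\end{proof}

\section{Relating two terms along an arc}\label{sec:arc}

The pull-back of $\Tbar$ to $\CC^g\times U^+$ is the divisor of a holomorphic function $\theta(u,t)$. For $h\in\cB$, define the holomorphic function
\[
\theta_h(t)=\theta(\omega(t)h(t),t)
\]
and the set
\[
Z(h)=\{t\in U:\ h(t)\in[0,1]^{2g}\text{ and $t$ is an isolated zero of }\theta_h\}.
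\]
If $nP\notin\Theta$, then for each $k\in\ZZ^{2g}$ the divisor of $\theta_{n\beta_P-k}$ is the restriction of $D_{nP}$ to $U^+$. So every point $t\in U$ of $D_{nP}$ lies in $Z(n\beta_P-k)$ for $k=\lfloor n\beta_P(t)\rfloor$.

We now allow the integers in this description to move along a real arc.

\begin{proposition}\label{prop:arc}
Let $P\in A(F)$ be nowhere constant, put $\beta=\beta_P$, and let $n$ be a positive integer. Let
\[
s\longmapsto(m(s),k(s),l(s),t(s))\in\RR\times\RR^{2g}\times\RR^{2g}\times U
\]
be real analytic on an open interval. Suppose that $t$ is non-constant, that $(m,k,l)$ stays in a semialgebraic set of dimension at most $1$, and that
\[
t(s)\in Z\bigl(n\beta-k(s)\bigr)\cap Z\bigl(m(s)\beta-l(s)\bigr)\qquad\text{for all }s.
\]
Then at least one of the following holds:
\begin{enumerate}
\item $fk$ is constant for some non-zero $f\in\End^0(A)$;
\item $m$ is constant, and $(m-n\chi)[\beta]=[\beta_R]$ for some $(\chi,R)\in\cG$.
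\end{enumerate}
\end{proposition}

\begin{proof}
By analyticity we may shrink the interval at will. So we may assume that $t'(s)\neq0$, extend all four functions holomorphically, and use $t$ as the variable on a small disc. Then $m,k,l$ are holomorphic on this disc and real on an arc in it. Their coordinates generate a field $L$ with $\trdeg_\CC L\leq1$. Put $z=z_P$ and
\[
u_1=nz-\omega k,\qquad u_2=mz-\omega l.
\]
Let $Y_1,Y_2$ be the holomorphic sections of $\cA$ with these logarithms. They lie in $\Tbar$ over the arc, hence over the whole disc. Let $\delta\in\{0,1\}$ be the transcendence degree of $L\cdot F(\tau,z)$ over $F(\tau,z)$.

\smallskip
\emph{Step 1: linear relations.} Let $f=mf_1+f_0$ with $f_0,f_1\in\End^0(A)$. Suppose that $f\beta=w$ on the arc, where the coordinates of $w$ lie in $L$. Multiplying by $\omega$ gives the holomorphic identity $f_az=\omega w$, whose right side has coordinates in $L(\tau)$. Lemma~\ref{lem:indep}(1) now has two consequences.
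\begin{enumerate}[(a)]
\item If $f_1=0$, then $\dim fA\leq1$. Indeed, the rank of $f_a$ equals the transcendence degree of $f_az$ over $\CC(\tau)$.
\item If $\delta=1$, then $f=0$ on the arc, and hence $w=0$. Indeed, in this case the coordinates of $z$ remain algebraically independent over $L(\tau)$.
\end{enumerate}

\smallskip
\emph{Step 2: the dimension inequality.} Apply Proposition~\ref{prop:AS} to $y=(P,Y_1,Y_2)$, to get $B\subset A^3$ and $c$. Since $P$ is nowhere constant, $B$ maps onto the first factor. Let $0\times H$, with $H\subset A^2$, be the identity component of the kernel. Then $\dim B=g+\dim H$.

Embed $\Fbar$ in an algebraic closure of the field of meromorphic functions on the disc, compatibly with the chosen branch of $c$. Let $V\subset A^2_{\Fbar}$ be the Zariski closure of the point $(Y_1,Y_2)$. It is irreducible, of dimension $\trdeg_FF(Y_1,Y_2)$. The fibre of $B+c$ over $P$ is a finite union of cosets of $H$ defined over $\Fbar$. So for one such coset $H'$ we have
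\[
V\subset H'\cap(\Theta\times\Theta).
\]
The coordinates of $u_1$ and $u_2$ lie in $L(\tau,z)$. Hence Proposition~\ref{prop:AS} and Lemma~\ref{lem:indep}(1) give $g+1+\delta+\dim V\geq g+\dim H+1$, that is,
\begin{equation}\label{eq:dim}
\dim V\geq\dim H-\delta.
\end{equation}

By Poincar\'e reducibility, there are $\varphi_1,\varphi_2\in\End^0(A)$ such that $B_\RR$ is the direct sum of $0\times H_\RR$ and the graph of $(\varphi_1,\varphi_2)$. On the arc, the Betti coordinates of $y$ are $(\beta,n\beta-k,m\beta-l)$, and those of $c$ are constant. It follows that on the arc
\begin{equation}\label{eq:betti}
\bigl((n-\varphi_1)\beta-k,\ (m-\varphi_2)\beta-l\bigr)\quad\text{is constant modulo }H_\RR.
\end{equation}
Let $p_1,p_2:A^2\to A$ be the projections and put $H_i=p_i(H)$.

\smallskip
\emph{Step 3: the case $H_1\neq A$.} Let $e\in\End^0(A)$ be an idempotent with kernel $H_1$, and put $f=e(n-\varphi_1)$. By \eqref{eq:betti}, the difference $f\beta-ek$ is constant on the arc. If $fA\neq eA$, choose $f'\in\End^0(A)$ that kills $fA$ but not $eA$. Then $f'e\neq0$ and $f'ek$ is constant, so (1) holds.

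Suppose instead that $fA=eA$. Then $f\neq0$. By (a), the subvariety $H_1$ has codimension $1$, and by (b) we have $\delta=0$. So \eqref{eq:dim} gives $V=H'$. Then $\Theta$ contains the coset $p_1(H')$ of $H_1$, and being irreducible it equals this coset. Since $\dim H_1=g-1>0$, this contradicts (i).

\smallskip
From now on we assume $H_1=A$. Then $V\neq H'$, because $p_1(V)\subset\Theta$. By \eqref{eq:dim}, we have $\delta=1$ and $V$ is a divisor in $H'$. Thus $V$ is a component of $H'\cap p_1^{-1}(\Theta)$, and $p_1(V)=\Theta$.

\smallskip
\emph{Step 4: we have $p_2(V)\neq p_2(H')$.} Suppose that equality holds. Then $Y_2+H_2\subset\Theta$, so $H_2\neq A$. Let $e$ be an idempotent with kernel $H_2$. By \eqref{eq:betti}, the difference $e(m-\varphi_2)\beta-el$ is constant on the arc. By (b), both $m$ and $el$ are constant.

Fix $s_0$. For $s$ near $s_0$ we have $l(s)-l(s_0)\in(H_2)_\RR$. So the point of $\cA_{t(s)}$ with Betti coordinates $m\beta(t(s))-l(s_0)$ lies in the fibre of $Y_2+H_2$, hence in $\Tbar$. This means that $\theta_{m\beta-l(s_0)}$ vanishes along the arc. But $t(s_0)$ is an isolated zero of this function, a contradiction.

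\smallskip
\emph{Step 5: $V$ is the graph of a symmetry.} By Step 4, the divisor $V$ is a component of $H'\cap p_2^{-1}(p_2(V))$. It is therefore invariant under the identity component $N\times0$ of $\ker(p_2|_H)$. Then $N$ preserves $p_1(V)=\Theta$, so $N=0$. Hence $\dim H\leq g$. As $H_1=A$, both $p_1|_H$ and $p_2|_H$ are isogenies, and $p_2(V)=\Theta$.

If an element of $H$ preserves $V$, then both its coordinates preserve $\Theta$, so it is zero. The translates of $V$ by $\ker(p_i|_H)$ are therefore distinct, and $p_i:V\to\Theta$ is birational for $i=1,2$. So $V$ is the graph of a birational automorphism of $\Theta$. Write $H_\RR$ as the graph of $\chi\in\End^0(A)^\times$. Since $V\subset H'$, the automorphism has the form $x\mapsto\chi x+R$, and $(\chi,R)\in\cG$.

By \eqref{eq:betti}, the difference
\[
\bigl(m-\varphi_2-\chi(n-\varphi_1)\bigr)\beta-(l-\chi k)
\]
is constant on the arc. By (b), both $m$ and $l-\chi k$ are constant. The relation $Y_2=\chi Y_1+R$ then shows that $(m-n\chi)\beta-\beta_R$ equals a constant $c'$ on the arc. The map $\omega\cdot((m-n\chi)\beta-\beta_R-c')$ is holomorphic on $U^+$ and vanishes on the arc, so it vanishes identically. This gives (2).
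\end{proof}

\section{Counting the common points}\label{sec:count}

Definable means definable in the o-minimal structure $\RR_{\mathrm{an}}$. We use uniform finiteness and analytic cell decomposition in this structure \cite{DM}. A \emph{block} of dimension $w$ is a connected definable open subset of a semialgebraic $C^1$-manifold of dimension $w$. We need the following form of the Pila--Wilkie theorem \cite{PW}.

\begin{theorem}[{Pila \cite[Theorem~3.6]{Pi}}]\label{thm:pila}
Let $(X_a)_a$ be a definable family of subsets of $\RR^d$ and let $\varepsilon>0$. There are finitely many definable families of blocks and a constant $c$ with the following property. For all $a$ and all $T\geq1$, the rational points of $X_a$ of height at most $T$ lie in at most $cT^\varepsilon$ blocks from these families, each contained in $X_a$.
\end{theorem}

The restriction of $(x,t)\mapsto\theta(\omega(t)x,t)$ to $[-2,2]^{2g}\times U'$ is definable, and so are the restrictions to $U'$ of a basis of $\cB$. Hence $(Z(h))_{h\in\cB}$ is a definable family.

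\begin{lemma}\label{lem:M}
There is an $M$ such that, for every $h\in\cB$, the set $Z(h)$ has at most $M$ elements and $\theta_h$ vanishes to order at most $M$ at each of them.
\end{lemma}

\begin{proof}
For $h\in\cB$ and $b\in\CC$, consider the isolated solutions of $\theta_h(t)=b$ with $t$ in the interior of $U'$ and $h(t)\in(-2,2)^{2g}$. They form a definable family of discrete sets, so their number has a uniform bound $M$. Taking $b=0$ gives the first assertion. A zero of order $j$ gives $j$ nearby solutions for small $b\neq0$, which gives the second.
\end{proof}

Fix $\kappa\geq1$. If $nP\notin\Theta$, let $E(P,n)$ be the set of points of $U$ that occur in $D_{nP}$ and in some term $D_{mP}$ with $1\leq m\leq n^\kappa$ and $m\neq n$.

\begin{proposition}\label{prop:cover}
Let $\Xi$ and $T_0$ be as in Lemma~\ref{lem:nosym}, and let $c_0,\varepsilon>0$. Let $P\in A(F)$ be nowhere constant, with $[\beta_P]\in\RR_{\geq c_0}\Xi$. Suppose that $nP\notin\Theta$ and that $T=n\|\beta_P\|\geq T_0$. Then $E(P,n)$ is a union of $O(T^\varepsilon)$ subsets, each of which has one of the following properties:
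\begin{enumerate}
\item it consists of a single point;
\item $t\mapsto f\lfloor n\beta_P(t)\rfloor$ is constant on it, for some non-zero $f\in\End^0(A)$.
\end{enumerate}
The implied constant is independent of $P$ and $n$.
\end{proposition}

\begin{proof}
For $h\in\cB$ and $\nu\in\RR$, put
\[
X_{h,\nu}=\bigl\{(m,k,l,t):\ m\geq0,\ m\neq\nu,\ t\in Z(\nu h-k)\cap Z(mh-l)\bigr\}.
\]
This is a definable family. By Lemma~\ref{lem:M}, each $(m,k,l)$ allows at most $M$ values of $t$. By cell decomposition, $X_{h,\nu}$ is therefore a union of graphs of continuous functions $t_j:X^j_{h,\nu}\to U$. Here $j$ runs over a fixed finite set, and the sets $X^j_{h,\nu}\subset\RR^{4g+1}$ and the functions $t_j$ vary in definable families.

Take $h=\beta=\beta_P$ and $\nu=n$. Every $t\in E(P,n)$ is the value of some $t_j$ at an integer point
\[
\bigl(m,\lfloor n\beta(t)\rfloor,\lfloor m\beta(t)\rfloor\bigr)\in X^j_{\beta,n}.
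\]
By our normalization of $\beta$, the height of this point is $O(n^\kappa(1+\|\beta\|))=O(T^\kappa)$. By Theorem~\ref{thm:pila} with exponent $\varepsilon/\kappa$, these points lie in $O(T^\varepsilon)$ blocks $W\subset X^j_{\beta,n}$. It remains to cover each $W$ by a bounded number of sets on which $t_j$ is constant or some $fk$ with $f\neq0$ is constant.

This is clear if $W$ is a point, so let $w=\dim W>0$. Decompose $W$ into analytic cells on which $t_j$ is analytic. The number of cells is bounded, because $W$ comes from one of finitely many definable families. Since $W$ is a manifold, the cells of dimension $w$ are dense in it. By continuity of $t_j$, it suffices to show that $t_j$ or some $fk$ is constant on each such cell $W^\circ$.

Suppose that none of these functions is constant on $W^\circ$. Then the equations $dt_j(v)=0$ and $f\,dk(v)=0$, for non-zero $f\in\End^0(A)$, define countably many proper analytic subsets of the tangent bundle of $W^\circ$. Choose a tangent vector $v$ outside all of them. The cell $W^\circ$ is open in $W$, so it is locally semialgebraic. Hence it contains a semialgebraic analytic arc with tangent vector $v$: take a linear map to $\RR^w$ that is a local chart on $W^\circ$, and lift a line segment.

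Along this arc, $t_j$ is non-constant, and so is $fk$ for every $f\neq0$. So alternative (2) of Proposition~\ref{prop:arc} holds, with $m\geq0$ and $m\neq n$. This contradicts Lemma~\ref{lem:nosym}.
\end{proof}

\begin{corollary}\label{cor:simple}
Suppose that $A$ is simple. For non-constant $P\in A(F)$ with $nP\notin\Theta$ and $T=n\|\beta_P\|$ large, we have $\#E(P,n)=O_\varepsilon(T^\varepsilon)$, uniformly in $P$ and $n$.
\end{corollary}

\begin{proof}
On a simple abelian variety, non-constant points are nowhere constant. By Lemma~\ref{lem:lattice}, we may take $\Xi$ to be the unit sphere and use one $c_0$ for all $P$. Every non-zero $f\in\End^0(A)$ is invertible. So on a subset of type (2) the vector $k=\lfloor n\beta_P(t)\rfloor$ is constant. Such a subset lies in $Z(n\beta_P-k)$ and has at most $M$ elements.
\end{proof}

For general $A$, the endomorphism $f$ may vary with $n$ among infinitely many kernels. We handle this by working with the unit sphere of $\End(A)\otimes\RR$.

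\begin{corollary}\label{cor:general}
Let $P\in A(F)$ be nowhere constant. There is an $\eta>0$ such that $\#E(P,n)=O(n^{2-\eta})$ for all $n$ with $nP\notin\Theta$.
\end{corollary}

\begin{proof}
Put $\beta=\beta_P$ and fix a norm on $\End(A)\otimes\RR$. We claim that there is an $\eta_0>0$ with
\begin{equation}\label{eq:area}
\operatorname{area}\{t\in U':\ |f\beta(t)-c|\leq r\}=O(r^{\eta_0}),
\end{equation}
uniformly for $f$ of norm $1$, $c\in\RR^{2g}$ and $0<r<1$.

By Lemma~\ref{lem:indep}(2), each $f\beta$ is non-constant and real analytic. So for each pair $(f,t)$, some coordinate of $f\beta$ has a non-zero derivative at $t$, of some order $j\geq1$ in some real direction. This derivative stays away from zero for all nearby $f$, on a small disc around $t$. If the $j$th derivative of a function on an interval stays away from zero, then the function is within $r$ of a given value on a set of length $O(r^{1/j})$. Fubini's theorem and the compactness of the set of pairs $(f,t)$ now give \eqref{eq:area}.

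Apply Proposition~\ref{prop:cover} with $\Xi=\{[\beta]/\|\beta\|\}$. Consider a subset $E'$ of type (2), and scale $f$ to norm $1$. For some $c$, we have $|f\beta-c|=O(1/n)$ on $E'$, hence also on the discs of radius $1/n$ centred on $E'$. On any disc of radius $1/n$ the vector $\lfloor n\beta\rfloor$ takes $O(1)$ values, so by Lemma~\ref{lem:M} such a disc contains $O(1)$ points of $E'$. The discs centred on $E'$ therefore have bounded overlap, and \eqref{eq:area} gives $\#E'=O(n^{2-\eta_0})$. The result follows with $\eta=\varepsilon=\eta_0/2$.
\end{proof}

\section{The points of a single term}\label{sec:single}

On a disc of radius about $1/n$, the section $nP$ is close to a complex line in one fibre. We use this to find points of $D_n$.

\begin{lemma}\label{lem:line}
Let $\theta_0$ be an entire function on $\CC^g$ defining an ample divisor on $\CC^g/\Lambda$. Let $b\in\CC^g$ be such that the image of $\CC b$ is Zariski dense. Then for every $u_0\in\CC^g$, the function $w\mapsto\theta_0(u_0+wb)$ has an isolated zero.
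\end{lemma}

\begin{proof}
By density the function is not identically zero. Suppose that it has no zero. We may take $\theta_0$ to be a normalized theta function, so that
\[
\psi(u)=|\theta_0(u)|e^{-\pi\mathcal H(u,u)/2}
\]
is $\Lambda$-periodic for a positive definite hermitian form $\mathcal H$. Our function then has order at most $2$, so it equals $e^{q(w)}$ for a polynomial $q$ of degree at most $2$. Choose a ray on which the quadratic term of $q$ has real part $\leq0$. Along this ray, $\psi(u_0+wb)$ tends to $0$. But a ray in a compact torus returns arbitrarily close to its starting point at arbitrarily large times, and $\psi(u_0)>0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:zoom}
Let $h_j\in\cB$ be a sequence with $T_j=\|h_j\|\to\infty$, such that $[h_j]/T_j$ tends to a generic element. Then all $t_0$ in a dense subset of $U^+$ have the following property.

For every sequence $t_j\to t_0$, put $k_j=\lfloor h_j(t_j)\rfloor$. Every subsequence of the functions
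\[
w\longmapsto\theta_{h_j-k_j}(t_j+w/T_j)
\]
has a further subsequence that converges locally uniformly on $\CC$ to an entire function with an isolated zero.
\end{lemma}

\begin{proof}
Let $h\in\cB$ represent the limit. Since $\omega$ and $\omega h$ are holomorphic, we have $\omega\,dh=b\,dt$ for a real analytic map $b:U^+\to\CC^g$. For non-zero $f\in\End^0(A)$, the map $f_ab$ is not identically zero, because $fh$ is non-constant. Moreover $\End(\cA_t)=\End(A)$ for all but countably many $t$, by (ii). So for almost every $t_0$, no non-zero endomorphism of $\cA_{t_0}$ kills $b(t_0)$. For such $t_0$, the image of $\CC b(t_0)$ is Zariski dense in $\cA_{t_0}$.

Pass to a subsequence on which $h_j(t_j)-k_j$ tends to some $x_0$. Then $h_j(t_j+w/T_j)-k_j$ tends locally uniformly to $x_0+dh_{t_0}(w)$. So our functions tend to $\theta(\omega(t_0)x_0+wb(t_0),t_0)$, and Lemma~\ref{lem:line} applies.
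\end{proof}

\begin{proposition}\label{prop:many}
Let $\Xi\subset\cM$ be a compact set of generic elements of norm $1$. There are $c,T_1>0$ with the following property. If $Q\in A(F)$ satisfies $[\beta_Q]\in\RR_{\geq T_1}\Xi$, then $Q\notin\Theta$, and $D_Q$ has at least $c\|\beta_Q\|^2$ distinct points in $U$.
\end{proposition}

\begin{proof}
Suppose not. Then there is a sequence $h_j=\beta_{Q_j}$ as in Lemma~\ref{lem:zoom} such that $\theta_{h_j}$ has $o(T_j^2)$ isolated zeros in $U$. Take $t_0$ as in that lemma, in the interior of $U$.

We claim that there are $r,\rho>0$ such that, for large $j$, every disc of radius $\rho/T_j$ with centre within $r$ of $t_0$ contains an isolated zero of $\theta_{h_j}$. Otherwise, along a subsequence, there are $t_j\to t_0$ and $\rho_j\to\infty$ such that $\theta_{h_j}$ has no isolated zero within $\rho_j/T_j$ of $t_j$. This contradicts Lemma~\ref{lem:zoom} and Hurwitz's theorem.

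There are $\gg T_j^2$ disjoint discs in $U$ as in the claim, which contradicts the choice of the $h_j$.
\end{proof}

For the limit in Theorem~A we also need to know that little of $D_n$ lies near the points of bad reduction. Let $\hat h$ be the quadratic part of the canonical height attached to $\Theta$. Since $Q\mapsto\deg D_Q$ is a Weil height for $\Theta$ \cite[Chapter~11]{La}, we have
\begin{equation}\label{eq:deg}
\deg D_n=n^2\hat h(P)+O(n).
\end{equation}

\begin{proposition}\label{prop:equi}
Let $P\in A(F)$ be nowhere constant. The measures $n^{-2}D_n$ on $S(\CC)$ converge, against compactly supported continuous functions, to a positive measure of total mass $\hat h(P)$.
\end{proposition}

\begin{proof}
Over $S$, write $\mathcal O(2\Tbar)=\mathcal L_+\otimes\mathcal L_-\otimes\mathcal L_0$. Here $\mathcal L_+$ is symmetric, $\mathcal L_-$ is antisymmetric, both are rigidified along the zero section, and $\mathcal L_0$ comes from $S$. Give $\mathcal L_\pm$ their canonical smooth metrics and $\mathcal L_0$ any smooth metric from $S$. Call the curvature forms $2\alpha_+$, $2\alpha_-$ and $2\alpha_0$. Then $[n]^*\alpha_+=n^2\alpha_+$ and $[n]^*\alpha_-=n\alpha_-$.

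Let $\mathbf s$ be the canonical section of $\mathcal O(\Tbar)$ and put $v_n=n^{-2}\log\|\mathbf s\circ\sigma_{nP}\|$. The Poincar\'e--Lelong formula gives
\[
n^{-2}D_n=\sigma_P^*(\alpha_++n^{-1}\alpha_-+n^{-2}\alpha_0)+dd^cv_n.
\]
The form $\sigma_P^*\alpha_+$ is semipositive, and its integral over $S(\CC)$ is $\hat h(P)$ by \cite[Theorem~B]{GV}. So it suffices to show that $v_n\to0$ in $L^1_{\mathrm{loc}}$ on the interior of each disc $U$.

On $U'$ we have $v_n\leq O(n^{-2})$, and $v_n+c|t|^2$ is subharmonic for a fixed $c$. Apply Lemma~\ref{lem:zoom} to $h_n=n\beta_P$, and evaluate at a $w$ where the limit function is non-zero. For a dense set of $t_0$, this shows that every subsequence has a further subsequence with points $t_n\to t_0$ and $v_n(t_n)\to0$.

By the compactness theorem for subharmonic functions and Hartogs' lemma \cite[Theorems 3.2.12 and 3.2.13]{Ho}, the sequence $(v_n)$ is relatively compact in $L^1_{\mathrm{loc}}$, and each limit is an upper semicontinuous function $v\leq0$ with $v(t_0)\geq0$ on that dense set. Hence $v=0$.
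\end{proof}

\section{Examples}\label{sec:examples}

The examples in this section are not used in the proofs. The first two apply the main theorems to constant abelian varieties.

\begin{example}[Weierstrass points]\label{ex:weierstrass}
Let $C$ be a complex curve of genus $g\geq2$ and $\mathcal L$ a line bundle of degree $d\geq1$, for instance the canonical bundle. For $nd>2g-2$, the Weierstrass points of order $n$ form the finite set
\[
W_n=\bigl\{x\in C:\ h^0\bigl(\mathcal L^n(-(nd-g+1)x)\bigr)>0\bigr\}.
\]
Let $J=\Pic^0(C)$ and $A=J_F$, and let $x\in C(F)$ be the generic point. Put
\[
P=\mathcal L(-dx),\qquad\Theta=\bigl\{\mathcal N\in A:\ h^0(\mathcal N((g-1)x))>0\bigr\}.
\]
Then $\Theta$ is a translate of the theta divisor, and the support of $D_n$ is $W_n$. The point $P$ is nowhere constant because $C$ generates $J$. Since $A$ has good reduction everywhere, we may take $\Omega=C$ in Theorem~C.

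So $W_n$ has $\gg n^2$ points, of which only $O(n^{2-\eta})$ lie in some $W_m$ with $m<n$. If $J$ is simple, then only $O_\varepsilon(n^\varepsilon)$ do.
\end{example}

\begin{example}[Division polynomials]
Let $C$ be a hyperelliptic curve of genus $g\geq2$ with a Weierstrass point $\infty$. Take $P=x-\infty$, and let $\Theta$ be the theta divisor based at $\infty$. Away from the finitely many Weierstrass points, the support of $D_n$ is the zero set of Cantor's $n$th division polynomial \cite{Ca}. By Theorem~A, for all large $n$ this polynomial has a root that it shares with no earlier non-zero division polynomial.
\end{example}

The next two examples concern the hypotheses.

\begin{example}
If $A$, $\Theta$ and $P$ are all defined over $K$, then every term is zero. So some condition on $P$ is needed.

Now let $(A,\Theta,P)$ be as in Theorem~A, and replace $\Theta$ by the union of $\Theta$ and its translate by $-P$. If $nP$ meets the first component, then $(n-1)P$ meets the second. So asymptotically at most half of each term is new, and the limit in Theorem~A fails for reducible divisors.
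\end{example}

\begin{example}
The bound in Theorem~B must depend on $\Theta$. Start with a symmetric $\Theta$ and translate it by $jP$. The new sequence satisfies $D_n=D_{2j-n}$ whenever these terms are defined, so no term with $j<n<2j$ has a primitive valuation. This is the symmetry $(\chi,R)=(-1,2jP)$ of Section~\ref{sec:sym}.
\end{example}

\section{Proof of the main theorems}\label{sec:proof}

We first reduce to Notation~\ref{not:setup}. The data $C$, $A$, $\Theta$ and any countable set of points of $A(F)$ are defined over a countable algebraically closed subfield of $K$, which we embed in $\CC$. The hypotheses and the divisors $D_n$ are compatible with extensions of algebraically closed constant fields. A failure of Theorem A or B is witnessed by countably many points, so we may assume $K=\CC$.

The stabilizer of $\Theta$ is finite, since $\Theta$ is ample. The quotient by it is an \'etale isogeny, and $\Theta$ is the pull-back of its image. Passing to this quotient gives (i). It preserves the hypotheses and does not change the divisors $D_Q$ on $S$.

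Conditions (ii) and (iii) hold after replacing $C$ by a finite cover. Over $S$, each $D_Q$ is then replaced by its pull-back. A point upstairs is primitive exactly when its image is, and the degrees of all divisors supported on $S$ are multiplied by the degree of the cover. We keep the name $S$ for its inverse image. The arguments above apply to this dense open set of points of good reduction as they stand. In the proofs below, the points outside $S$ enter only through \eqref{eq:deg}, which holds before and after these reductions.

\begin{proof}[Proof of Theorem C]
Cover $\Omega$ by finitely many discs $U$. Part (1) follows from Corollary~\ref{cor:general}, and part (2) from Corollary~\ref{cor:simple}.
\end{proof}

\begin{proof}[Proof of Theorem A]
The class $[\beta_P]$ is generic by Lemma~\ref{lem:indep}(2). By Proposition~\ref{prop:many}, for large $n$ the term $D_n$ is defined and has $\gg n^2$ distinct points in $U$. By Corollary~\ref{cor:general}, only $O(n^{2-\eta})$ of them occur in earlier terms. So $D_n$ has $\gg n^2$ primitive valuations. In particular $\hat h(P)>0$, by \eqref{eq:deg}.

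Let $\phi:S(\CC)\to[0,1]$ be continuous with compact support. By Theorem~C and the multiplicity bound of Lemma~\ref{lem:M}, the part of $D_n-D_n^{\mathrm{new}}$ on the support of $\phi$ has degree $o(n^2)$. If $\mu$ is the limit measure of Proposition~\ref{prop:equi}, then
\[
\liminf_{n\to\infty}n^{-2}\deg D_n^{\mathrm{new}}\geq\int\phi\,d\mu.
\]
The supremum of the right side over all $\phi$ is $\hat h(P)$. Together with \eqref{eq:deg}, this gives the stated limit.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $P\in A(F)$ be non-constant, let $n\geq1$, and put $T=n\|\beta_P\|$. By Lemma~\ref{lem:lattice}, Proposition~\ref{prop:many} applies with $\Xi$ the unit sphere. So for large $T$, the term $D_{nP}$ is defined and has at least $cT^2$ points in $U$. By Corollary~\ref{cor:simple}, only $O(T)$ of them occur in earlier terms. All constants here are independent of $P$ and $n$. Hence there is a $T_2$ such that $D_{nP}$ has a primitive valuation whenever $n\|\beta_P\|\geq T_2$.

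The classes $[\beta_P]$ are non-zero vectors in the lattice of Lemma~\ref{lem:lattice}. If $c_0$ is the least norm of such a vector, then $N=\lceil T_2/c_0\rceil$ is a Zsigmondy bound for every non-constant $P$. Only finitely many lattice vectors have norm less than $T_2$. For $P$ outside the corresponding cosets of the constant points, every term has a primitive valuation.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} F.~Barroero and L.~Capuano, \emph{Linear relations in families of powers of elliptic curves}, Algebra Number Theory 10 (2016).

\bibitem{BCT} F.~Barroero, L.~Capuano and A.~Turchet, \emph{Greatest common divisor results on semiabelian varieties and a conjecture of Silverman}, Res. Number Theory 10 (2024).

\bibitem{Bu} A.~Buium, \emph{The $abc$ theorem for abelian varieties}, Internat. Math. Res. Notices (1994).

\bibitem{Ca} D.~G. Cantor, \emph{On the analogue of the division polynomials for hyperelliptic curves}, J. Reine Angew. Math. 447 (1994).

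\bibitem{CH} J.~Cheon and S.~Hahn, \emph{The orders of the reductions of a point in the Mordell--Weil group of an elliptic curve}, Acta Arith. 88 (1999).

\bibitem{CDMZ} P.~Corvaja, J.~Demeio, D.~Masser and U.~Zannier, \emph{On the torsion values for sections of an elliptic scheme}, J. Reine Angew. Math. 782 (2022).

\bibitem{DM} L.~van den Dries and C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

\bibitem{Gao17} Z.~Gao, \emph{A special point problem of Andr\'e--Pink--Zannier in the universal family of abelian varieties}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 17 (2017).

\bibitem{Gao20} Z.~Gao, \emph{Mixed Ax--Schanuel for the universal abelian varieties and some applications}, Compos. Math. 156 (2020).

\bibitem{GV} T.~Gauthier and G.~Vigny, \emph{The geometric dynamical Northcott and Bogomolov properties}, arXiv:1912.07907.

\bibitem{GHT} D.~Ghioca, L.-C. Hsia and T.~J. Tucker, \emph{A variant of a theorem by Ailon--Rudnick for elliptic curves}, Pacific J. Math. 295 (2018).

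\bibitem{HP} P.~Habegger and J.~Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 49 (2016).

\bibitem{Ho} L.~H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.

\bibitem{IMSSS} P.~Ingram, V.~Mah\'e, J.~H. Silverman, K.~E. Stange and M.~Streng, \emph{Algebraic divisibility sequences over function fields}, J. Aust. Math. Soc. 92 (2012).

\bibitem{La} S.~Lang, \emph{Fundamentals of Diophantine geometry}, Springer, 1983.

\bibitem{MZ} D.~Masser and U.~Zannier, \emph{Torsion anomalous points and families of elliptic curves}, Amer. J. Math. 132 (2010).

\bibitem{Na} B.~Naskr\k{e}cki, \emph{Divisibility sequences of polynomials and heights estimates}, New York J. Math. 22 (2016).

\bibitem{NS} B.~Naskr\k{e}cki and M.~Streng, \emph{Primitive divisors of elliptic divisibility sequences over function fields with constant $j$-invariant}, arXiv:1904.12393.

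\bibitem{Ne} A.~Neeman, \emph{The distribution of Weierstrass points on a compact Riemann surface}, Ann. of Math. (2) 120 (1984).

\bibitem{NN} K.-H. Nguyen-Dang and Q.-K. Nguyen, \emph{Remarks on a theorem of Silverman}, arXiv:2607.09002.

\bibitem{Ot} N.~Ottolini, \emph{Singular intersections in families of abelian varieties}, arXiv:2506.15344.

\bibitem{Pi} J.~Pila, \emph{O-minimality and the Andr\'e--Oort conjecture for $\CC^n$}, Ann. of Math. (2) 173 (2011).

\bibitem{PW} J.~Pila and A.~J. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. 133 (2006).

\bibitem{Si88} J.~H. Silverman, \emph{Wieferich's criterion and the $abc$-conjecture}, J. Number Theory 30 (1988).

\bibitem{Si05} J.~H. Silverman, \emph{Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups}, Monatsh. Math. 145 (2005).

\bibitem{Si13} J.~H. Silverman, \emph{Primitive divisors, dynamical Zsigmondy sets, and Vojta's conjecture}, J. Number Theory 133 (2013).

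\bibitem{SV} J.~H. Silverman and J.~F. Voloch, \emph{Multiple Weierstrass points}, Compositio Math. 79 (1991).

\bibitem{Sl} R.~Slob, \emph{Primitive divisors of sequences associated to elliptic curves over function fields}, New York J. Math. 28 (2022).

\bibitem{Ue} K.~Ueno, \emph{Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Math. 439, Springer, 1975.

\bibitem{UU} D.~Ulmer and G.~Urz\'ua, \emph{Transversality of sections on elliptic surfaces with applications to elliptic divisibility sequences and geometric surfaces}, Selecta Math. (N.S.) 28 (2022).

\end{thebibliography}

\end{document}
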